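# Sharp effective threshold dynamics for the cubic Klein–Gordon equation in three dimensions, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing cubic Klein–Gordon equation on $\mathbb R^{1+3}$ with energy at most slightly above that of the ground state $Q$, and without symmetry. For every solution that scatters forward in time, we show that $\iint_{t>0}u^4$ is an explicit multiple of $\log(1/D)$ up to an effectively bounded error, where $D$ is the distance from its data to the non-scattering data. This extends a theorem of Gómez and Krieger, which concerns a family of radial data near $Q$, and it improves their error term. We also determine, with an effective error, the largest scattering norm at each energy below that of $Q$. The main tool is a Morawetz estimate, made coercive by applying the sharp Gagliardo–Nirenberg inequality on hyperboloids.

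## 1. Introduction

We study real solutions of
$$(\Box+1)u=u^3,\qquad u[0]=(u,u_t)(0)\in\mathcal H:=H^1(\mathbb R^3)\times L^2(\mathbb R^3),\qquad \Box=\partial_t^2-\Delta. \tag{1.1}$$
No symmetry is imposed. Norms without a subscript are those of $\mathcal H$. The conserved energy is
$$E(u_0,u_1)=\tfrac12\|u_1\|_2^2+J(u_0),\qquad J(f)=\tfrac12\|f\|_{H^1}^2-\tfrac14\|f\|_4^4 .$$
We write $S(I)=L^3(I;L^6_x)$. Let $\mathcal S$ be the set of data whose solution exists for all $t\ge0$ and lies in $S([0,\infty))$. These are the data that scatter to zero forward in time.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$, and put
$$m=J(Q),\qquad d(U)=\inf_{\pm,\,y}\|U\mp(Q(\cdot-y),0)\|.$$
The operator $L_+=-\Delta+1-3Q^2$ has one negative eigenvalue $-k^2$, with eigenfunction $\rho>0$, $\|\rho\|_2=1$.

Payne and Sattinger [PS] proved global existence when $E<m$ and $K_0(u_0):=\|u_0\|_{H^1}^2-\|u_0\|_4^4\ge0$. Ibrahim, Masmoudi and Nakanishi [IMN] proved that
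$$A(s):=\sup\{\|u\|_{S(\mathbb R)}: E\le s,\ K_0(u_0)\ge0\}$$
is finite for $s<m$. Nakanishi and Schlag [NS1, NS2] classified the solutions with energy slightly above $m$. Near $Q$, scattering and blow-up are separated by a center-stable manifold $\mathcal M$, formed by the solutions that stay near the translates of $Q$. These scattering proofs use compactness and give no computable bounds.

Gómez and Krieger [GK] obtained effective bounds for radial solutions. For $u[0]\in\mathcal M$ near $(Q,0)$ and $\phi[0]=u[0]-(a\rho,0)$ with $a>0$ small, they show that
$$-d_*\le\|\phi\|_{S([0,\infty))}-k^{-1/3}\|Q\|_6\log^{1/3}(1/a)\le C_* \tag{1.2}$$
with computable $d_*,C_*$. They bound the radial version of $A$ by an induction on energy in which each step costs a triple exponential.

Leading-order logarithmic laws below the threshold were found, by compactness, by Duyckaerts and Merle [DuM] for energy-critical equations and by Ma [Ma] for the intercritical NLS. Scattering proofs without compactness were given by Dodson and Murphy [DoM] for NLS, and by Guo and Shen [GS] for radial Klein–Gordon equations in the plane.

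Our main result needs neither symmetry nor closeness to $Q$.

**Theorem 1.1.** *There is an effective $\varepsilon_*>0$ with the following property. Let $u[0]\in\mathcal S$ satisfy $E\le m+\varepsilon_*$ and $\|u[0]\|\le M$, and let $D=\operatorname{dist}(u[0],\mathcal H\setminus\mathcal S)$. Then, with effective implied constants,*
$$\int_0^\infty\!\!\int u^4\,dx\,dt=\frac{\|Q\|_4^4}{k}\log\frac1D+O_M(1), \tag{1.3}$$
$$\|u\|_{S([0,\infty))}^3=\Gamma\,\frac{\|Q\|_6^3}{k}\log\frac1D+O_M(1)\quad\text{for some }\ 1\le\Gamma\le1+C(E-m)_+ . \tag{1.4}$$
*If $u[0]$ is even in $x$, in particular if it is radial, one can take $\Gamma=1$.*

For the data considered in [GK], and their non-radial analogues, we obtain the following.

**Theorem 1.2.** *There is an effective $\eta_1>0$ with the following property. Let $u$ satisfy $\|u[0]-(Q,0)\|\le\eta_1$ and $d(u[t])\le\eta_1$ for all $t\ge0$. For $0<a\le\eta_1$, the data $\phi[0]=u[0]-(a\rho,0)$ lie in $\mathcal S$, and*
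$$\int_0^\infty\!\!\int\phi^4\,dx\,dt=\frac{\|Q\|_4^4}{k}\log\frac1a+O(1).$$
*If $u[0]$ is even, then*
$$\|\phi\|_{S([0,\infty))}=k^{-1/3}\|Q\|_6\log^{1/3}(1/a)+O\big(\log^{-2/3}(1/a)\big). \tag{1.5}$$
*The implied constants are effective and independent of $u$ and $a$. In general, if $\beta_\infty$ is the limiting velocity of the soliton in $u$, then*
$$\lim_{a\to0}\frac{\|\phi\|^3_{S([0,\infty))}}{\log(1/a)}=(1-|\beta_\infty|^2)^{-1/4}\,\frac{\|Q\|_6^3}{k}. \tag{1.6}$$

**Theorem 1.3.** *For $0<\delta<m$, with an effective implied constant,*
$$A(m-\delta)^3=\frac{\|Q\|_6^3}{k}\log\frac1\delta+O(1).$$

**Remark.** In (1.5) the two constants of (1.2) are replaced by an error that tends to zero. Taking for $u$ a slowly moving soliton in (1.6) shows that the factor $\Gamma$ in (1.4) is needed. No such factor appears in (1.3), because the space-time measure is Lorentz invariant.

**Remark.** Some restriction on the energy is necessary: (1.3) is false with $\varepsilon_*=m$ (Proposition 7.1). We do not determine the best $\varepsilon_*$. Nor do we treat data of large momentum for which only the Lorentz invariant mass is close to $m$.

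**Remark.** A constant is called *effective* if a finite procedure computes it from $Q$ and from the constants of the linear estimates we quote, namely the Sobolev, Strichartz and dispersive estimates and the resolvent bound (6.2). All constants below are effective. The procedure is an explicit formula except in Lemma 8.1, where it is a terminating search, as in the last section of [GK].

The proof has two stages. In Sections 2–5 we bound solutions that stay away from the ground states. The energy flux through any 1-Lipschitz graph $t=h(x)$ dominates the static energy of $u(h(x),x)$, so the variational structure is available on every such graph. On hyperboloids it makes a Morawetz estimate coercive for the focusing equation. Morawetz estimates of this form, and the covering of concentration points by finitely many cones, go back to Nakanishi's work on the defocusing equation [Na].

In Sections 6–7 we show that a solution passes near the ground states at most once. If the passage lasts a proper time $\tau$, it contributes $\|Q\|_4^4\tau+O(1)$ to $\iint u^4$, and it amplifies perturbations by a factor comparable to $e^{k\tau}$. Section 8 proves two static lemmas.

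## 2. Solutions away from the ground states

We have $\|Q\|_2^2=m$, $\|\nabla Q\|_2^2=3m$ and $\|Q\|_4^4=4m$. For $f\in H^1$ put
$$\alpha(f)=\frac{\|\nabla f\|_2}{\|\nabla Q\|_2},\qquad \nu(f)=\frac{\|f\|_2}{\|Q\|_2},\qquad\theta(f)=\alpha(f)\nu(f).$$
The sharp Gagliardo–Nirenberg inequality [We] reads
$$\tfrac34\|f\|_4^4\le\theta(f)\|\nabla f\|_2^2. \tag{2.1}$$

**Proposition 2.1.** *There are $c_1,C>0$ with the following property. Let $0<r\le1$, and let $u$ be a solution on an interval $I$ with $E\le m+c_1r^2$. Suppose $\alpha(u(t))<1$ and $d(u[t])\ge r$ for all $t\in I$. Then $\|u\|_{S(I)}\le e^{C/r}$.*

We use the following standard facts, for which see [NS1, Chapter 2]. If $(\Box+1)u=F_1+F_2$ and $6\le q\le9$, then
$$\|u[\cdot]\|_{L^\infty\mathcal H}+\|u\|_{S}+\|u\|_{L^2L^q}\lesssim\|u[t_0]\|+\|F_1\|_{L^1L^2}+\|F_2\|_{L^2W^{1,6/5}}. \tag{2.2}$$
Suppose $u$ solves (1.1) with $\|u\|_{S(I)}\le K$, and let $t_0\in I$ and $C_K=e^{C(1+K^3)}$. Then any solution with $\|\tilde u[t_0]-u[t_0]\|\le C_K^{-2}$ exists on $I$, and
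$$\|\tilde u[\cdot]-u[\cdot]\|_{L^\infty(I;\mathcal H)}+\|\tilde u-u\|_{S(I)}\le C_K\|\tilde u[t_0]-u[t_0]\|. \tag{2.3}$$
A solution continues as long as it is bounded in $\mathcal H$. Finally, Hölder's inequality gives
$$\|u\|_S^3\le\|u\|_{L^\infty L^4}\|u\|_{L^2L^8}^2,\qquad\|f\|_4^4\le\|f\|_2\|f\|_6^3. \tag{2.4}$$

**Lemma 2.2.** *Let $U=(u_0,u_1)$ and $\alpha=\alpha(u_0)$, and suppose $\varsigma:=(2(E(U)-m)_+/m)^{1/2}\le1$.*

1. *If $\alpha\le1$, then $\|U\|\lesssim1$ and $\theta(u_0)\le1-\frac18(1-\alpha)+\varsigma$.*
2. *If $\alpha\ge1$, then $\|u_0\|_{H^1}^2\ge m\,(4+(\alpha^2-1)-2\varsigma)$.*
3. *In all cases, $\min(d(U),1)\lesssim|1-\alpha|+\varsigma$.*

*Proof.* With $\nu=\nu(u_0)$, the definition of $E$ can be rearranged as
$$(\nu-\alpha^3)^2+\frac{\|u_1\|_2^2}{m}+\frac{4m\alpha^3\nu-\|u_0\|_4^4}{2m}=(1-\alpha^2)^2(2+\alpha^2)+\frac{2(E-m)}m. \tag{2.5}$$
By (2.1), each term on the left is nonnegative. Hence $|\nu-\alpha^3|\le|1-\alpha^2|\sqrt{2+\alpha^2}+\varsigma$.

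If $\alpha\le1$, then (2.5) bounds $\|U\|$. Also $\alpha\sqrt{2+\alpha^2}\le\frac{\sqrt3}2(1+\alpha^2)$, so $\theta\le\alpha^4+\frac{\sqrt3}2(1-\alpha^4)+\varsigma$. This gives part 1.

If $\alpha\ge1$, then $\sqrt{2+\alpha^2}\le\alpha+1$, so $\nu\ge1-(\alpha^2-1)-\varsigma$. Inserting this in $3\alpha^2+\nu^2\ge3\alpha^2+2\nu-1$ gives part 2. Part 3 is proved in Section 8. ∎

If $c_1$ is small, part 3 shows that, for $0<r\le 1$,
$$E(U)\le m+c_1r^2\ \text{ and }\ d(U)\ge r\quad\Longrightarrow\quad|1-\alpha|\gtrsim r\gg\varsigma. \tag{2.6}$$
In particular $1-\alpha(u(t))$ cannot change sign while these conditions hold.

In proving Proposition 2.1 we may take $I$ compact. By (2.3), at the cost of changing $r$ and $c_1$ by fixed factors, we may also take $u$ smooth with compact spatial support. We do so in Sections 3–5, except in Lemma 5.1, which does not need it.

## 3. Energy on Lipschitz graphs

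Call $h:\mathbb R^3\to I$ *admissible* if it is 1-Lipschitz. For a smooth function $w(t,x)$ put
$$w^h(x)=w(h(x),x),\qquad w[h]=\big(w^h,\ \sqrt{1-|\nabla h|^2}\,(w_t)^h\big).$$

**Lemma 3.1.** *Under the hypotheses of Proposition 2.1, there is $\kappa\simeq r$, with $\kappa\le\frac12$, such that every admissible $h$ satisfies*
$$\|u[h]\|\lesssim1,\qquad\theta(u^h)\le1-\kappa .$$

*Proof.* Suppose $(\Box+1)w=w^3+F$, and let $e$ be the energy density of $w$. Then $\partial_te=\operatorname{div}(w_t\nabla w)+w_tF$. Since $\nabla(w^h)=(\nabla w+w_t\nabla h)^h$, completing the square gives
$$E(w[h])=\int(e+w_t\nabla w\cdot\nabla h)(h(x),x)\,dx.$$
For $t_0\in I$ and $0\le s\le1$, the function $h_s=t_0+s(h-t_0)$ is admissible. Differentiating and integrating by parts, we get
$$\frac d{ds}E(w[h_s])=\int(h-t_0)\,(w_tF)(h_s(x),x)\,dx. \tag{3.1}$$
Taking $w=u$ shows that $E(u[h])=E$.

We claim that $d(u[h])\gtrsim r$. We may assume that $d(u[h])$ is small and, replacing $u$ by $-u$ if necessary, that it is attained at $Q_y=Q(\cdot-y)$. Apply (3.1) with
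$$w=u-Q_y,\qquad F=3Q_y^2w+3Q_yw^2,\qquad t_0=h(y).$$
We have $|h-t_0|\le|x-y|$, and $Q$ decays exponentially. Also $1-|\nabla h_s|^2\ge1-s^2$. So, as long as $\|w[h_s]\|$ is small,
$$\Big|\frac d{ds}E(w[h_s])\Big|\lesssim(1-s^2)^{-1/2}\|w[h_s]\|^2\simeq(1-s^2)^{-1/2}E(w[h_s]).$$
The factor $(1-s^2)^{-1/2}$ is integrable. Gronwall's inequality and continuity, run from $s=1$ down to $s=0$, give $r\le\|w[t_0]\|\lesssim\|w[h]\|$. This proves the claim.

If $c_1$ is small, Lemma 2.2(3) now gives $|1-\alpha(u^h)|\gtrsim r$ for every admissible $h$. By continuity along $h_s$, we get $1-\alpha(u^h)\gtrsim r$. Lemma 2.2(1) finishes the proof. ∎

## 4. A Morawetz estimate in light cones

**Lemma 4.1.** *Under the hypotheses of Proposition 2.1, for every $(t_0,x_0)\in\mathbb R^{1+3}$,*
$$\int_{I\cap[t_0+1,\infty)}\int_{|x-x_0|<t-t_0}\frac{u^4}{t-t_0}\,dx\,dt\lesssim\frac1r .$$

*Proof.* Translate $(t_0,x_0)$ to the origin. The region becomes $\mathcal C=\{a\le t\le b,\ |x|<t\}$ with $a\ge1$. Put $\xi=x/t$ and
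$$\mathcal L=\tfrac12(u_t^2-|\nabla u|^2-u^2)+\tfrac14u^4,\qquad e=u_t^2-\mathcal L,$$
$$p=-u_t\nabla u,\qquad T_{ij}=\partial_iu\,\partial_ju+\delta_{ij}\mathcal L .$$
Equation (1.1) gives
$$\partial_te+\operatorname{div}p=0,\qquad\partial_tp_i+\partial_jT_{ij}=0,\qquad\mathcal L=\tfrac14\Box(u^2)-\tfrac14u^4. \tag{4.1}$$

*Step 1: an upper bound.* Let $P^0=\xi\cdot p-\frac12(1+|\xi|^2)e$ and $P^j=\xi_iT_{ij}-\frac12(1+|\xi|^2)p_j$. By (4.1),
$$\partial_tP^0+\partial_jP^j=\frac1t\Big(|\nabla u+\xi u_t|^2-\frac{3-|\xi|^2}4u^4\Big)+q\,\Box(u^2),\qquad q=\frac{3-|\xi|^2}{4t}.$$
Integrate over $\mathcal C$ and move $\Box$ onto $q$, noting that $|\Box q|\lesssim t^{-3}$. The terms on $t=a$ and $t=b$ are $O(1)$.

On the mantle $|x|=t$ we have $P^0-\xi_jP^j=-(u_t+\xi\cdot\nabla u)^2$. Thus all the mantle terms involve only $u$ and $u_t+\xi\cdot\nabla u$. They are $O(\|u^h\|_{H^1}^2)$, where $h$ is $|x|$ truncated to $[a,b]$, and so they are $O(1)$ by Lemma 3.1. Therefore
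$$\iint_{\mathcal C}\frac1t\Big(|\nabla u+\xi u_t|^2-\frac34u^4\Big)dx\,dt\le C. \tag{4.2}$$

*Step 2: a lower bound.* Put $\mathcal D=|\nabla u+\xi u_t|^2-\frac34(1+\kappa)u^4$. We claim that
$$\Phi(s):=\int_a^s\!\!\int_{|x|<t}t\,\mathcal D\,dx\,dt\ge-Cs\qquad(a\le s\le b). \tag{4.3}$$
For $\varrho>0$, let $h$ be $\sqrt{\varrho^2+|x|^2}$ truncated to $[a,s]$, and let $f=u^h$. On $G=\{a<h<s\}$ we have $\nabla h=\xi$, so $\nabla f=\nabla u+\xi u_t$.

Let $G'$ be the part of $G$ where $h$ is within $1$ of $a$ or $s$, and set
$$\epsilon_\varrho=\int_{G'}(|\nabla f|^2+f^2+f^4)\,dx,\qquad g=\min(1,h-a,s-h)\,f .$$
Then $\|g\|_2\le\|f\|_2\lesssim1$ and $\|\nabla g\|_2^2\le\int_G|\nabla f|^2+C\epsilon_\varrho\lesssim1$. By Lemma 3.1, $\theta(g)\le1-\kappa+C\epsilon_\varrho$. Applying (2.1) to $g$ gives
$$\frac34\int_Gf^4\le(1-\kappa)\int_G|\nabla f|^2+C\epsilon_\varrho .$$
Hence $\int_G\mathcal D(h(x),x)\,dx\ge-C\epsilon_\varrho$.

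Now integrate against $\varrho\,d\varrho$, which equals $t\,dt$ at fixed $x$. The sets $G'$ sweep out subsets of two time slabs of thickness one, on which $t\le s$. So $\int\epsilon_\varrho\,\varrho\,d\varrho\lesssim s$, and (4.3) follows.

Integrating by parts,
$$\iint_{\mathcal C}\frac{\mathcal D}t\,dx\,dt=\frac{\Phi(b)}{b^2}+2\int_a^b\frac{\Phi(s)}{s^3}\,ds\ge-C .$$
Subtracting this from (4.2) gives $\kappa\iint_{\mathcal C}u^4/t\lesssim1$. ∎

## 5. Proof of Proposition 2.1

The next lemma uses the splitting of Duhamel's formula familiar from [Ta, DoM]. Let $\omega=\sqrt{1-\Delta}$, and let $C_0$ be the bound for $\|U\|$ in Lemma 2.2(1).

**Lemma 5.1.** *There are $0<\sigma<\|Q\|_6/10$, $\eta_2>0$ and $L\ge1$ with the following property. Let $u$ be a solution on $[T_0,T']$ with $\|u[t]\|\le C_0$, and let $T_0+L\le T\le T'$. Suppose that the free evolution of $u[T_0]$ has $S([T,T'])$-norm at most $\sigma$, and that $\|u(t)\|_4\le\eta_2$ on $[T-L,T]$. Then $\|u\|_{S([T,T'])}\le3\sigma$.*

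*Proof.* On subintervals of $[T-L,T]$, (2.2) and (2.4) give $\|u\|_{L^2L^8}\lesssim1+\eta_2\|u\|^2_{L^2L^8}$. By continuity $\|u\|_{L^2L^8}\lesssim1$, and so $\|u\|^3_{S([T-L,T])}\lesssim\eta_2$.

Next consider
$$F(t)=\int_{T_0}^{T-L}\omega^{-1}\sin((t-s)\omega)\,u^3(s)\,ds .$$
It is the difference of the free evolutions of $u[T-L]$ and $u[T_0]$, so it is bounded in $L^\infty H^1\cap L^2L^8$. For $N\ge1$ we have the dispersive estimate
$$\|P_{\le N}\omega^{-1}e^{it\omega}\|_{L^1\to L^\infty}\lesssim N^{3/2}|t|^{-3/2}.$$
For $t\ge T$ it gives $\|P_{\le N}F(t)\|_\infty\lesssim N^{3/2}L^{-1/2}$, whence $\|F(t)\|_4\lesssim N^{3/4}L^{-1/4}+N^{-1/4}$. Taking $N=L^{1/4}$ and using (2.4), we get $\|F\|_{S([T,T'])}\lesssim L^{-1/48}$. Thus
$$\|u\|_{S([T,t])}\le\sigma+CL^{-1/48}+C\eta_2+C\|u\|^3_{S([T,t])}.$$
Choose $\sigma$ small, then $L$ and $\eta_2$, and conclude by continuity in $t$. ∎

Call an interval of length $L$ *quiet* if $\|u(t)\|_4\le\eta_2$ on it. We have
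$$\|f\|_4^4\lesssim\sup_x\|f\|^2_{L^4(B(x,1))}\|f\|_{H^1}^2,\qquad\|u(t)-u(t')\|_4\lesssim|t-t'|^{1/4}.$$
So if $\|u(t_j)\|_4>\eta_2$, there is a point $x_j$ such that, for a fixed $c\in(0,1)$,
$$\int_{B(x_j,1)}u(t)^4\,dx\gtrsim1\qquad\text{for }|t-t_j|\le c. \tag{5.1}$$

**Lemma 5.2.** *Under the hypotheses of Proposition 2.1, every subinterval of $I$ of length $e^{C/r}$ contains a quiet interval.*

*Proof.* Suppose $[0,(2N+2)L]\subset I$ contains no quiet interval. For $1\le j\le N$, choose $t_j\in[2jL,(2j+1)L]$ and $x_j$ satisfying (5.1). Go through the indices in increasing order, and select $j$ if $|x_j-x_i|>t_j-t_i+2$ for every previously selected $i$.

The function equal to $t_i$ on $B(x_i,1)$, for each selected $i$, is 1-Lipschitz on the union of these disjoint balls. It extends to an admissible $h$. By (5.1) and Lemma 3.1, the number of selected indices is $O(\|u^h\|_4^4)=O(1)$.

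For each $j$ there is a selected $i\le j$ with $|x_j-x_i|\le t_j-t_i+2$. The cylinder in (5.1) then lies in the region of Lemma 4.1 with vertex $(t_i-5,x_i)$, and it contributes at least a constant multiple of $1/j$ to that integral. Summing over the selected $i$ gives $\sum_{j\le N}1/j\lesssim1/r$. Hence $N\le e^{C/r}$. ∎

*Proof of Proposition 2.1.* Let $T_0=\min I$. Split $I$ into $O(1)$ intervals on each of which the free evolution of $u[T_0]$ has $S$-norm at most $\sigma$. By Lemmas 5.1 and 5.2, each of them consists of an initial part of length at most $e^{C/r}$ and a possibly empty remainder on which $\|u\|_S\le3\sigma$. On the initial part we use $\|u(t)\|_6\lesssim1$. ∎

## 6. Above the ground state energy

### 6.1. An effective no-return lemma

The following is a version of the one-pass theorem of [NS1, NS2]. As there, the proof uses virial identities.

**Lemma 6.1.** *There are $r_0>0$ and $C_*\ge1$ with the following property. Let $0<r\le r_0$, and let $u$ be a solution on $[T_1,T_2]$ with $E\le m+c_1r^2$. If $d(u[T_1])\le r$ and $d(u[T_2])\le r$, then $d(u[t])\le C_*r$ on $[T_1,T_2]$.*

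*Proof.* Passing to a subinterval, we may assume that $d=r$ at both ends and $d\ge r$ in between. By (2.3) applied to the static solutions, it suffices to show that $\ell:=T_2-T_1\lesssim1$. By (2.6), the sign of $1-\alpha(u(t))$ is constant.

If $\alpha>1$, Lemma 2.2(2) gives
$$\frac d{dt}\langle u,u_t\rangle=3\|u_t\|_2^2+\|u\|_{H^1}^2-4E\gtrsim r. \tag{6.1}$$
Since $|\langle u,u_t\rangle|\lesssim r$ at both ends, we get $\ell\lesssim1$.

Now let $\alpha<1$, and suppose $\ell$ is large. By (2.1) and Lemma 2.2(1),
$$K_2(u):=\|\nabla u\|_2^2-\tfrac34\|u\|_4^4\gtrsim r\|\nabla u\|_2^2 .$$
The free evolution of $(Q,0)$ is $O(t^{-1})$ in $L^6$. So, for $r_0$ small and a fixed $L'$, the free evolution of $u[T_1]$ has $S([T_1+L',\infty))$-norm at most $\sigma$. On the other hand,
$$\|u\|_{S([T_2-1,T_2])}=\|Q\|_6+O(r)>3\sigma.$$
By Lemma 5.1, the interval $[T_1+L',T_2-1]$ contains no quiet interval. Then (5.1) and (2.1) give $\int_{T_1}^{T_2}\|\nabla u\|_2^2\,dt\gtrsim\ell$, and hence $\int_{T_1}^{T_2} K_2\,dt\gtrsim r\ell$.

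Let $u[T_j]$ be at distance $r$ from $\pm(Q(\cdot-y_j),0)$, with $y_1=0$. Put $R=4(\ell+1/r)$. Compare $u$ with the small solution obtained by cutting $u[T_1]$ off to $|x|\ge1/r$. Finite speed of propagation shows that $u[t]$ is $O(r)$ in $H^1\times L^2(|x|>R/2)$ throughout $[T_1,T_2]$. In particular $|y_2|\le3R/4$.

Let $\chi_R$ be a cutoff at scale $R$ that equals $1$ on $|x|\le R$, and set
$$\mathcal X=\int\chi_R\,x\,e\,dx,\qquad\mathcal V=\int\chi_R\,u_t\big(x\cdot\nabla u+\tfrac32u\big)\,dx .$$
The momentum $\int p\,dx$ is conserved and is $O(r)$. So (4.1) gives
$$\dot{\mathcal X}=O(r),\qquad\dot{\mathcal V}=-K_2(u)+O(r^2).$$
Expanding about the ground state at $T_j$ gives
$$|\mathcal X(T_j)-my_j|+|\mathcal V(T_j)|\lesssim r(1+|y_j|)+r^2R .$$
The bounds on $\mathcal X$ imply $|y_2|\lesssim rR$, and then $|\mathcal V(T_j)|\lesssim r^2R$. Therefore $r\ell\lesssim r^2R=4(r^2\ell+r)$. For $r_0$ small this gives $\ell\lesssim1$. ∎

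### 6.2. Solutions near the ground states

The kernel of $L_+$ is spanned by the $\partial_jQ$. Let $P_0$ be the orthogonal projection onto it, let $P_d$ be the projection onto $\operatorname{span}(\rho,\nabla Q)$, and let $P_c=1-P_d$.

By Lemma 8.2, $L_+$ has no eigenvalue in $(0,1]$ and no resonance at $1$. Hence $\langle L_+f,f\rangle\simeq\|f\|_{H^1}^2$ when $f=P_cf$. The limiting absorption principle [Ag, JK] then gives
$$\sup_{z\in\mathbb C\setminus[1,\infty)}\big\|\langle x\rangle^{-3}(L_+-z)^{-1}P_c\langle x\rangle^{-3}\big\|_{L^2\to L^2}\lesssim1. \tag{6.2}$$

For a small velocity $\beta\in\mathbb R^3$ put $\gamma=(1-|\beta|^2)^{-1/2}$. Split $z=x-y$ into its components parallel and orthogonal to $\beta$, and define
$$F_{\beta,y}(x)=F(\gamma z_\parallel+z_\perp),\qquad\mathbf F=(F_{\beta,y},-\beta\cdot\nabla F_{\beta,y}),$$
$$\psi^\pm=e^{\mp k\gamma\beta\cdot z}\rho_{\beta,y},\qquad Y^\pm=\big(\psi^\pm,(\pm k/\gamma-\beta\cdot\nabla)\psi^\pm\big).$$
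Thus $\mathbf Q$ is a moving soliton, and $Y^\pm$ are the data of the boosts of $e^{\pm kt}\rho$. For pairs $V=(v_1,v_2)$ and $Z=(z_1,z_2)$ put
$$\mathcal AV=\big(v_2,(\Delta-1+3Q_{\beta,y}^2)v_1\big),\qquad\mathcal B=\mathcal A+\beta\cdot\nabla,\qquad\Omega(V,Z)=\langle v_2,z_1\rangle-\langle v_1,z_2\rangle .$$
Then $\Omega(\mathcal AV,Z)=-\Omega(V,\mathcal AZ)$ and $\Omega(Y^+,Y^-)=2k$. Lorentz invariance gives
$$\mathcal B\partial_{y_j}\mathbf Q=0,\quad\mathcal B\partial_{\beta_j}\mathbf Q=\partial_{y_j}\mathbf Q,\quad\mathcal BY^\pm=\pm\frac k\gamma Y^\pm,\quad\mathcal B\mathbf F=-\big(0,(L_+F)_{\beta,y}\big). \tag{6.3}$$

In this subsection and in Proposition 6.3 we assume that $d(u[t])\le\eta$ on $I=[T_1,T_2]$, where $\eta$ is below a small constant. After possibly replacing $u$ by $-u$, the solution is near the translates of $+Q$.

The form $\Omega$ is nondegenerate on the span of the vectors $\partial_{y_j}\mathbf Q,\partial_{\beta_j}\mathbf Q$. So the implicit function theorem gives unique $C^1$ parameters $\beta(t),y(t)$ with
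$$u[t]=\mathbf Q+V,\qquad\Omega(V,\partial_{y_j}\mathbf Q)=\Omega(V,\partial_{\beta_j}\mathbf Q)=0,\qquad|\beta|+\|V\|\simeq d(u[t]).$$
If $u$ is even, uniqueness forces $\beta=y=0$. We have $\partial_tV=\mathcal AV+\mathcal R$, where
$$\mathcal R=(0,3Q_{\beta,y}v_1^2+v_1^3)-(\dot y-\beta)\cdot\partial_y\mathbf Q-\dot\beta\cdot\partial_\beta\mathbf Q .$$
If $Z$ is any of the families in (6.3), with $F$ smooth and exponentially decaying, then
$$\frac d{dt}\Omega(V,Z)=-\Omega(V,\mathcal BZ)+\Omega(\mathcal R,Z)+O\big(\|V\|(|\dot y-\beta|+|\dot\beta|)\big). \tag{6.4}$$
Applying this to the orthogonality conditions yields
$$|\dot y-\beta|+|\dot\beta|+\|\mathcal R\|\lesssim\|v_1\|_6^2. \tag{6.5}$$
For $\lambda_\pm=\pm\Omega(V,Y^\mp)/2k$ it yields
$$\dot\lambda_\pm=\pm(k/\gamma)\lambda_\pm+O(\|v_1\|_6^2). \tag{6.6}$$

Let $L_y$, $\rho_y$, $Q_y$ and $P_{0,y}$ denote translates by $y$, and write $d=d(u[t])$. Expanding the energy about $(Q_y,0)$ gives
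$$E-m=\tfrac12\|v_2-\beta\cdot\nabla Q_y\|_2^2+\tfrac12\langle L_yv_1,v_1\rangle+O(d^3).$$
Here $\langle v_i,\nabla Q_y\rangle=O(d^2)$ for $i=1,2$, and $\langle v_1,\rho_y\rangle=\lambda_++\lambda_-+O(d^2)$. Hence
$$d(u[t])^2\lesssim(E-m)_++\lambda_+^2+\lambda_-^2. \tag{6.7}$$
Finally, define the *proper time* $\tau(t)=\int_{T_1}^t\gamma(s)^{-1}ds$.

**Proposition 6.2.** *With constants independent of $I$,*
$$\|v_1\|_{L^2(I;L^6)}+\|\lambda_\pm\|_{L^1(I)}+\|\dot\beta\|_{L^1(I)}\lesssim\eta. \tag{6.8}$$
*For $H\in\{Q^3,Q^5,Q\rho^2\}$, $j\in\{0,1\}$ and $t\in I$,*
$$\Big|\int_{T_1}^t\gamma^{j/2}\langle v_1,H_{\beta,y}\rangle\,ds\Big|\lesssim\eta. \tag{6.9}$$
*Consequently*
$$\int_I\!\int u^4=\|Q\|_4^4\,\tau(T_2)+O(\eta),\qquad\|u\|_{S(I)}^3=\|Q\|_6^3\int_I\gamma^{1/2}\,d\tau+O(\eta). \tag{6.10}$$

*Proof.* We compare the moving potential with a static one, following an idea of Beceanu [Be].

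Let $X=\|v_1\|_{L^2L^6}$. Integrate (6.6) backward from $T_2$ for $\lambda_+$ and forward from $T_1$ for $\lambda_-$. This gives $\|\lambda_\pm\|_{L^1\cap L^\infty}\lesssim\eta+X^2$.

*Step 1: free local decay.* For $\mathsf m\in\{1,\omega^{-1},\nabla\omega^{-1}\}$ and $|z|\le|t|/2$,
$$\|\langle x-z\rangle^{-3}\,\mathsf m\,e^{it\omega}\langle x\rangle^{-3}\|_{L^2\to L^2}\lesssim\langle t\rangle^{-3/2}. \tag{6.11}$$
Indeed, for $|t|\ge1$ the kernel is $O(|t|^{-3/2})$ on $|x|\le\frac34|t|$ by stationary phase, and the weights are $O(|t|^{-3})$ outside balls of radius $|t|/8$.

Put $\|Z\|_{\rm loc}=\|\langle x-y(t)\rangle^{-3}(z_1,\nabla z_1,z_2)\|_{L^2_{t,x}}$, and let $\mathcal A_0$ be the free generator. Since $|\dot y|\lesssim\eta$, estimate (6.11), a $TT^*$ argument and Young's inequality give
$$\partial_tZ=\mathcal A_0Z+\mathcal R+(0,G)\ \Longrightarrow\ \|Z\|_{\rm loc}\lesssim\|Z(T_1)\|+\|\mathcal R\|_{L^1\mathcal H}+\|\langle x-y\rangle^3G\|_{L^2_{t,x}}. \tag{6.12}$$

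*Step 2: the moving frame.* Let $g(t,x)=v_1(t,x+y(t))$ and $\|g\|_{\mathcal Z}=\|\langle x\rangle^{-3}g\|_{L^2_{t,x}}$. With $\mathsf T_zf=f(\cdot+z)$, define
$$\mathcal K_yg(t)=\int_{T_1}^t\mathsf T_{y(t)-y(s)}\,\omega^{-1}\sin((t-s)\omega)\big(3Q^2g(s)\big)\,ds .$$
Let $\mathcal K_0$ be the same operator without the translation. Using (6.12) with $G=3Q_{\beta,y}^2v_1$, and then with $G=3(Q_{\beta,y}^2-Q_y^2)v_1$, we get
$$\|V\|_{\rm loc}\lesssim\eta+X^2+\|g\|_{\mathcal Z},\qquad\|g-\mathcal K_yg\|_{\mathcal Z}\lesssim\eta+X^2+\eta\|g\|_{\mathcal Z}.$$
Since $\|(\mathsf T_z-1)\omega^{-1}\|_{L^2\to L^2}\le|z|$, estimate (6.11) also gives
$$\|\mathcal K_y-\mathcal K_0\|_{\mathcal Z\to\mathcal Z}\lesssim\int_0^\infty\min(\eta t,\langle t\rangle^{-3/2})\,dt\lesssim\eta^{1/5}.$$

*Step 3: the static estimate.* The function $f=\mathcal K_0g$ solves $f_{tt}+L_+f=3Q^2(g-\mathcal K_0g)$ with zero data. By (6.2) and Plancherel's theorem in time, $\|P_cf\|_{\mathcal Z}\lesssim\|g-\mathcal K_0g\|_{\mathcal Z}$. Hence
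$$\|g\|_{\mathcal Z}\lesssim\|g-\mathcal K_0g\|_{\mathcal Z}+\|P_dg\|_{L^2_{t,x}}.$$
The orthogonality conditions and the definition of $\lambda_\pm$ give
$$\|P_dg\|_{L^2_{t,x}}\lesssim\|\lambda_++\lambda_-\|_{L^2}+\eta\|V\|_{\rm loc}.$$

Combining these estimates gives $\|V\|_{\rm loc}\lesssim\eta+X^2$. Then (2.2), with $F_2=3Q^2_{\beta,y}v_1$, gives $X\lesssim\eta+X^2$. Continuity in $T_2$ yields $X\lesssim\eta$, and (6.8) follows.

*Step 4: the linear terms.* Each $H$ is radial, so $F=L_+^{-1}H$ exists and is smooth and exponentially decaying. By (6.3)–(6.5),
$$\frac d{dt}\Omega(V,\gamma^{j/2}\mathbf F)=-\gamma^{j/2}\langle v_1,H_{\beta,y}\rangle+O(\|v_1\|_6^2).$$
This proves (6.9). To obtain (6.10), integrate in time the expansions
$$\|u\|_4^4=\gamma^{-1}\|Q\|_4^4+4\langle v_1,Q_{\beta,y}^3\rangle+O(\|v_1\|_6^2),$$
$$\|u\|_6^3=\gamma^{-1/2}\|Q\|_6^3+3\gamma^{1/2}\|Q\|_6^{-3}\langle v_1,Q_{\beta,y}^5\rangle+O(\|v_1\|_6^2).\qquad∎$$

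### 6.3. Growth of perturbations

**Proposition 6.3.** *Let $\tilde u$ be a second solution. Put $W=\tilde u[t]-u[t]$, $w_0=\|W(T_1)\|$ and $\mu=\Omega(W,Y^-)/2k$. If $e^{k\tau(T_2)}w_0\le\eta$, then $\tilde u$ exists on $I$, and*
$$\|W(t)-e^{k\tau(t)}\mu(T_1)Y^+\|\lesssim\big(\eta+e^{-k(t-T_1)/2}\big)e^{k\tau(t)}w_0. \tag{6.13}$$

*Proof.* By continuity we may assume $\|W(t)\|\le C_1e^{k\tau(t)}w_0$ for a large fixed $C_1$, since the estimates below improve this bound when $\eta$ is small. Put $b=\|v_1\|_6+\|W\|$. Then
$$\|b\|_{L^2\cap L^\infty}+\|W\|_{L^1\mathcal H}\lesssim\eta.$$
The equation for $W=(w_1,w_2)$ is $\partial_tW=\mathcal AW+(0,Bw_1)$, where
$$B=6Q_{\beta,y}v_1+3v_1^2+3uw_1+w_1^2 .$$
Write $W=\mu Y^++Z$, so that $\Omega(Z,Y^-)=0$. Since $\psi^+\psi^-=\rho_{\beta,y}^2$, identities (6.3) and (6.5) give
$$\dot\mu=\dot\Theta\,\mu+O\big(b\|Z\|+(\|v_1\|_6^2+\|W\|)|\mu|\big),\qquad\partial_tZ=\mathcal AZ+O_{\mathcal H}(b\|W\|),$$
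where
$$\Theta(t)=k\tau(t)+\frac3k\int_{T_1}^t\langle v_1,(Q\rho^2)_{\beta,y}\rangle\,ds .$$
By (6.9), $\Theta=k\tau+O(\eta)$.

Define $n\simeq\|Z\|$ by
$$n^2=\|z_2\|_2^2+\langle L_yz_1,z_1\rangle+2k^2\langle z_1,\rho_y\rangle^2+\tfrac{k^2}{16}\|P_{0,y}z_1\|_2^2 .$$
As $|\beta|+|\dot y|\lesssim\eta$, the energy identity gives
$$\frac d{dt}n^2=4k^2\langle z_1,\rho_y\rangle\langle z_2,\rho_y\rangle+\tfrac{k^2}8\langle P_{0,y}z_1,z_2\rangle+O(\eta n^2+b\|W\|n).$$
The condition $\Omega(Z,Y^-)=0$ implies $\langle z_2+kz_1,\rho_y\rangle=O(\eta n)$. So the first term is at most $C\eta n^2$. The second is at most $\frac k4n^2$.

Hence $\tilde\mu=e^{-\Theta}\mu$ and $\tilde n=e^{-\Theta}n$ satisfy
$$\dot{\tilde n}\le-\tfrac k2\tilde n+Cb|\tilde\mu|,\qquad|\dot{\tilde\mu}|\lesssim b\tilde n+(\|v_1\|_6^2+\|W\|)|\tilde\mu| .$$
The first inequality gives
$$\tilde n(t)\lesssim e^{-k(t-T_1)/2}w_0+\eta\|\tilde\mu\|_\infty,\qquad\|\tilde n\|_{L^2}\lesssim w_0+\eta\|\tilde\mu\|_\infty .$$
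The second then gives $\|\tilde\mu-\mu(T_1)\|_\infty\lesssim\eta w_0$. This proves (6.13). ∎

We record one more fact. By (2.4), $\|\nabla u\|_2^2\le2E+\frac1{16}\|u\|_6^6$. So if $E<3m/2$, then
$$u[0]\in\mathcal S\ \Longrightarrow\ \alpha(u(t))<1\text{ for some arbitrarily large }t. \tag{6.14}$$

**Corollary 6.4.** *There are constants $1\gg\eta\gg r\gg a_0>0$ with the following property. Suppose that $E\le m+c_1r^2$, that $\|u[T_1]-(Q,0)\|\le r$, and that $d(u[t])\le C_*r$ on $[T_1,T_2]$. Suppose also that*
$$a:=\eta\,e^{-k\tau(T_2)}/\|\rho\|_{H^1}\le a_0 .$$
*Let $u^\pm$ be the solutions with $u^\pm[T_1]=u[T_1]\pm(a\rho,0)$. Then $u^+[T_1]\notin\mathcal S$, while $u^-$ is global forward in time and*
$$\|u^-\|_{S([T_2,\infty))}+\sup_{t\ge T_2}\|u^-[t]\|\lesssim1 .$$

*Proof.* We have $L_+Q=-2Q^3$, so $k^2\ge2\|Q\|_4^4/\|Q\|_2^2=8$. Therefore
$$\langle\nabla Q,\nabla\rho\rangle=\langle Q^3-Q,\rho\rangle=(k^2/2-1)\langle Q,\rho\rangle>0 .$$
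Apply Proposition 6.3, in which $\mu(T_1)=\pm\frac a2(1+O(r))$. If $a_0$ is small, then $e^{-k(T_2-T_1)/2}\le\eta$, and (6.13) gives
$$\|\nabla u^\pm(T_2)\|_2^2-3m=\pm\frac\eta{\|\rho\|_{H^1}}\big(\langle\nabla Q,\nabla\rho\rangle+O(\eta)\big)+O(r).$$
Fix $\eta$ small, and then $r\ll\eta$. We obtain $\pm(\alpha(u^\pm(T_2))-1)\gtrsim\eta$, and hence $d(u^\pm[T_2])>2C_*r$.

For $a_0$ small we also have $d(u^\pm[T_1])\le2r$ and $E(u^\pm)\le m+c_1(2r)^2$. By Lemma 6.1, $d(u^\pm[t])>2r$ for all $t\ge T_2$ in the interval of existence. By (2.6), the sign of $\alpha-1$ persists. Now use (6.14) for $u^+$, and Lemma 2.2(1) with Proposition 2.1 for $u^-$. ∎

## 7. Proofs of the theorems

Fix $\eta,r,a_0$ as in Corollary 6.4, and set $\varepsilon_*=c_1r^2$.

*Proof of Theorem 1.1.* Since $(Q,0)\notin\mathcal S$, we have $D\le M+\|Q\|_{H^1}$.

Suppose first that $d(u[t])>r$ for all $t\ge0$. Then $\alpha<1$ throughout, by (2.6) and (6.14). Proposition 2.1 and (2.4) bound both space-time norms, and (2.3) gives $D\gtrsim1$. The theorem follows in this case.

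Otherwise, let $T_1\le T_2$ be the first and last times with $d(u[t])\le r$. The last time exists because, by (2.3), each such time starts a unit interval on which $\|u\|_S\gtrsim1$. By Lemma 6.1, $d(u[t])\le C_*r$ on $[T_1,T_2]$. Write $\tau=\tau(T_2)$.

*The outer intervals.* On $[T_2,\infty)$ we have $\alpha<1$, so $\|u[t]\|$ and the $S$-norm are $O(1)$. The same holds on $[0,T_1]$ if $\alpha<1$ there.

Suppose instead that $T_1>0$ and $\alpha>1$ on $[0,T_1]$. Integrating (6.1) gives first $T_1\lesssim_M1$ and then $\int_0^{T_1}\|u[t]\|^2dt\lesssim_M1$. Since
$$\frac d{dt}\|u[t]\|^2=2\langle u^3,u_t\rangle\lesssim\|u[t]\|^4,$$
Gronwall's inequality bounds $\|u[t]\|$ on $[0,T_1]$ in terms of $M$. This also bounds $\|u\|_{S([0,T_1])}$.

*The norms.* By (2.4) and (6.10),
$$\int_0^\infty\!\!\int u^4=\|Q\|_4^4\,\tau+O_M(1),\qquad\|u\|^3_{S([0,\infty))}=\|Q\|_6^3\int_{T_1}^{T_2}\gamma^{1/2}d\tau+O_M(1).$$
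By (6.7) and (6.8),
$$0\le\int_{T_1}^{T_2}(\gamma^{1/2}-1)\,d\tau\lesssim\int_{T_1}^{T_2}|\beta|^2d\tau\lesssim(E-m)_+\tau+1 .$$
For even data, $\gamma=1$. It therefore remains to prove $D\simeq_Me^{-k\tau}$.

*The lower bound for $D$.* Apply (2.3) on $[0,T_1]$, Proposition 6.3 on $[T_1,T_2]$, and (2.3) again on $[T_2,\infty)$. We find that if $\|\tilde u[0]-u[0]\|\le c_Me^{-k\tau}$, then $\tilde u[0]\in\mathcal S$ and
$$\sup_{t\ge0}\|\tilde u[t]-u[t]\|\lesssim_Me^{k\tau}\|\tilde u[0]-u[0]\|. \tag{7.1}$$

*The upper bound for $D$.* We may assume that $\tau$ is large in terms of $M$. After a translation and a change of sign, Corollary 6.4 gives data $u^+[T_1]\notin\mathcal S$ at distance $\eta e^{-k\tau}$ from $u[T_1]$. By (2.3), $u^+$ extends back to $t=0$, and $\|u^+[0]-u[0]\|\lesssim_Me^{-k\tau}$. ∎

*Proof of Theorem 1.2.* Take $\eta_1\le a_0$ so small that $E\le m+c_1r^2$. Put $T_1=0$, and define $T_2$ by $a\|\rho\|_{H^1}e^{k\tau(T_2)}=\eta$. Then $k\tau(T_2)=\log(1/a)+O(1)$.

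By Corollary 6.4, $\phi[0]\in\mathcal S$, and the interval $[T_2,\infty)$ contributes $O(1)$ to both $\iint\phi^4$ and $\|\phi\|_S^3$. By (6.13), $\int_0^{T_2}\|\phi[t]-u[t]\|\,dt\lesssim\eta$. So (6.10) gives
$$\int_0^\infty\!\!\int\phi^4=\|Q\|_4^4\,\tau(T_2)+O(1),\qquad\|\phi\|^3_{S([0,\infty))}=\|Q\|_6^3\int_0^{T_2}\gamma^{1/2}d\tau+O(1).$$
For even data $\gamma=1$, and taking cube roots gives (1.5). In general, (6.8) shows that $\beta(t)$ has a limit $\beta_\infty$. Since $T_2\to\infty$ as $a\to0$, we obtain (1.6). ∎

*Proof of Theorem 1.3.* Let $E\le m-\delta$ and $K_0(u_0)\ge0$. Then $\|u_0\|_{H^1}^2\le4J(u_0)<4m$, so $\alpha(u_0)<1$ by Lemma 2.2(2). Since $|E-m|\lesssim d^2$ when $d\le1$, we have $d(u[t])\gtrsim\sqrt\delta$. By (2.6), $\alpha<1$ for all time. Proposition 2.1 already gives $\|u\|_{S(\mathbb R)}\le e^{C/\sqrt\delta}$.

Now argue as in the proof of Theorem 1.1, on the whole time axis. Either $\|u\|_{S(\mathbb R)}\lesssim1$, or there is an interval $[T_1,T_2]$ on which $d\le C_*r$ and
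$$\|u\|^3_{S(\mathbb R)}=\|Q\|_6^3\,\tau(T_2)+O(1).$$
In the second case put $\Lambda=\max(|\lambda_+|,|\lambda_-|)$. By (6.7), $\Lambda\simeq d\gtrsim\sqrt\delta$. So (6.6) becomes $\dot\lambda_\pm=\pm(k/\gamma)\lambda_\pm+O(\Lambda^2)$, and $\lambda_+^2-\lambda_-^2$ is increasing.

Hence there is $t_0\in[T_1,T_2]$ such that $\Lambda=|\lambda_-|$ before $t_0$ and $\Lambda=|\lambda_+|$ after it. On these two intervals,
$$\frac d{dt}\log\Lambda=-\frac k\gamma+O(\Lambda)\qquad\text{and}\qquad\frac d{dt}\log\Lambda=\frac k\gamma+O(\Lambda),$$
respectively. As $\int\Lambda\,dt\lesssim1$ by (6.8), we get
$$k\tau(T_2)\le2\log\frac1{\Lambda(t_0)}+C\le\log\frac1\delta+C.$$

For the lower bound we may assume that $\delta$ is small. The data $(Q-a\rho,0)$ have $K_0>0$ and $E=m-\frac12k^2a^2+O(a^3)$. Choose $a\simeq\sqrt\delta$ with $E\le m-\delta$, and apply (1.5) with $u=Q$ in both time directions. ∎

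**Proposition 7.1.** *Formula (1.3) fails if $\varepsilon_*$ is replaced by $m$.*

*Proof.* For small $a$, choose compactly supported data $U_a$ within $a^2$ of $(Q-a\rho,0)$, and let $u$ be the corresponding solution. Then $E(U_a)<m$. By Theorems 1.1 and 1.2, the distance from $U_a$ to $\mathcal H\setminus\mathcal S$ is comparable to $a$. Thus $e^{k\tau}\simeq1/a$ in (7.1).

Fix a small constant $c$. Take $T$ so large that $\int_T^\infty\!\int u^4\le1$ and that the free evolution of $u[T]$ has $S([T,\infty))$-norm at most $c$. Let $\Phi=U_a+U_a(\cdot-z)$ with $|z|$ very large. Then $E(\Phi)<2m$ and $\|\Phi\|\lesssim1$. By finite speed of propagation, the solution $\phi$ with data $\Phi$ satisfies
$$\int_0^T\!\!\int\phi^4\ge2\,\frac{\|Q\|_4^4}k\log\frac1a-C .$$

Let $\|Z\|\le ca$. On $[0,T]$, the solution with data $\Phi+Z$ equals $\tilde u_1+\tilde u_2-w$, where these three solutions have data $U_a+Z$, $U_a(\cdot-z)+Z$ and $Z$. By (7.1), at time $T$ it equals $u[T]+u[T](\cdot-z)+O_{\mathcal H}(c)$. Its free evolution from time $T$ is therefore small in $S([T,\infty))$, and so it scatters.

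Hence $\operatorname{dist}(\Phi,\mathcal H\setminus\mathcal S)\ge ca$. This contradicts (1.3) as $a\to0$. ∎

## 8. Explicit coercivity and the spectral gap

### 8.1. Effective stability of the ground state

By (2.1), $\|f\|_4^4\le\|f\|_{H^1}^4/4m$. By concentration-compactness [Li] and uniqueness [Kw], every maximizing sequence with $\|f\|_{H^1}^2\le4m$ approaches the set $\mathcal Q=\{\pm Q(\cdot-y)\}$. We make this effective by a search like the radial one in [GK], preceded by a localization step.

**Lemma 8.1.** *Given $\epsilon>0$, one can compute $n$ such that $\|f\|_{H^1}^2\le4m$ and $\|f\|_4^4\ge4m-1/n$ imply $\operatorname{dist}_{H^1}(f,\mathcal Q)<\epsilon$.*

*Proof.* Since $\|f-Q\|_{H^1}^2\le2\langle Q-f,Q^3\rangle$, it suffices to treat the distance in $L^4$.

Translate $f$ so that $\|f\|_{L^4(B(0,1))}\gtrsim1$. One of the shells $j<|x|<j+1$, $1\le j\le n$, carries $O(1/n)$ of $\|f\|_{H^1}^2$. Cut $f=f_1+f_2$ in that shell, with $f_1$ the inner part, and put $A_i=\|f_i\|_{H^1}^2$. Then
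$$A_1+A_2\le4m+C/n,\qquad4m-C/n\le\|f_1\|_4^4+\|f_2\|_4^4\le(A_1^2+A_2^2)/4m .$$
Hence $A_1A_2\lesssim1/n$. Since $A_1\gtrsim1$, we get $A_2\lesssim1/n$.

Let $V_n$ be spanned by sufficiently many Dirichlet eigenfunctions of the cube $[-n-1,n+1]^3$. The number needed is explicit. Projecting $f_1$ onto $V_n$ and multiplying by $1-O(1/n)$, we find $g\in V_n$ with
$$\|g\|_{H^1}^2\le4m,\qquad\|f-g\|_4\le C_2n^{-1/2},\qquad\|g\|_4^4\ge4m-C_2n^{-1/2}.$$
So $n$ has the required property if $C_2n^{-1/2}<\epsilon/2$ and the following test holds:

> Every $g\in V_n$ with $\|g\|_{H^1}^2\le4m$ satisfies $\|g\|_4^4<4m-C_2n^{-1/2}$ or $\operatorname{dist}_{L^4}(g,\mathcal Q)<\epsilon/2$.

The test holds for all large $n$, by the qualitative result quoted above. It consists of strict inequalities for computable Lipschitz functions on a compact finite-dimensional ball. When it holds, it can therefore be certified on a sufficiently fine net. Searching over all $n$ and all mesh sizes terminates. ∎

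*Proof of Lemma 2.2(3).* We may assume that $\kappa:=|1-\alpha|+\varsigma$ is small. By (2.5), $\|u_1\|_2\lesssim\kappa$, and both $\|u_0\|_{H^1}^2$ and $\|u_0\|_4^4$ equal $4m+O(\kappa)$. Lemma 8.1, applied to $(1-C\kappa)u_0$, shows that $d=d(U)$ is below any prescribed constant once $\kappa$ is effectively small.

Up to sign and translation, write $u_0=Q+v$ with $v\perp\nabla Q$ and $\|(v,u_1)\|\simeq d$. The function $Y=x\cdot\nabla Q$ satisfies $L_+Y=-2\Delta Q$ and $\langle L_+Y,Y\rangle=-3m$. Split $v=sY+v'$ with $\langle L_+Y,v'\rangle=0$. Since $3m(\alpha^2-1)=\langle L_+Y,v\rangle+O(d^2)$, we have $|s|\lesssim|1-\alpha|+d^2$.

As in [GK], write $v'=a\rho+f$ and $Y=b\rho+g$, with $f,g$ in the range of $P_c$. Then
$$k^2ab=\langle L_+g,f\rangle,\qquad\langle L_+g,g\rangle=k^2b^2-3m .$$
The Cauchy–Schwarz inequality gives $k^2a^2\le(1-\frac{3m}{k^2b^2})\langle L_+f,f\rangle$, and so $\langle L_+v',v'\rangle\gtrsim\|v'\|_{H^1}^2$. Hence
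$$E-m=\tfrac12\|u_1\|_2^2+\tfrac12\langle L_+v,v\rangle+O(d^3)\ge cd^2-Cs^2-Cd^3 .$$
This gives $d\lesssim\kappa$. ∎

### 8.2. The spectral gap

**Lemma 8.2.** *On $L^2(\mathbb R^3)$, the operator $L_+$ has no eigenvalue in $(0,1]$ and no resonance at $1$.*

This was checked numerically in [DS] and proved for radial functions in [CHS]. For non-radial functions see also Li and Yang [LY]. We use only [CHS], and give a direct argument for angular momenta $l\ge1$.

*Proof.* A resonance with $l\ge1$ decays like $|x|^{-l-1}$, so it would be an eigenfunction. It thus suffices to exclude eigenvalues in $(0,1]$ of
$$L_l=-\partial_r^2+l(l+1)r^{-2}+1-3Q^2,\qquad r=|x|.$$

Put $\xi=-rQ'/Q>0$, $Z=r^2Q^2$ and $\zeta=(Z-r^2)/\xi$. These tend to $0,0,3$ as $r\to0$, and they satisfy
$$r\xi'=\xi(\xi-1+\zeta),\qquad rZ'=2Z(1-\xi),\qquad r\zeta'=\zeta(3-3\xi-\zeta)-2r^2 .$$
The Pohozaev function $rQ^2(\xi^2-\xi+\frac12Z-r^2)$ vanishes at $0$ and at infinity. Its derivative is $\frac12r^2Q^2(Q^2-4)$ and $Q$ is decreasing, so the function is positive. This gives
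$$r\xi'>Z/2,\qquad\xi>1-\zeta/2 .$$
Consequently $Z+2(1-\xi)^2$ decreases while $\xi\le1$, and $Z$ decreases afterwards. Hence $Z\le2$. For $l\ge2$ this gives $L_l-1\ge-\partial_r^2$, which settles those cases.

For $l=1$, the positive function $\varphi=-rQ'$ satisfies $L_1\varphi=0$ and $r\varphi'/\varphi=\zeta-1$. With $\mathsf A=\partial_r-\varphi'/\varphi$ we have $L_1=\mathsf A^*\mathsf A$ and
$$\mathsf A\mathsf A^*=-\partial_r^2+1+r^{-2}\mathcal W,\qquad\mathcal W=2\zeta^2-4\zeta+3Z-2r^2 .$$
The operator $\mathsf A$ maps an eigenfunction of $L_1$ with positive eigenvalue to an eigenfunction of $\mathsf A\mathsf A^*$ in $H^1_0(0,\infty)$ with the same eigenvalue. By the strict Hardy inequality, it suffices to show that $\mathcal W\ge-\frac14$.

*The region $Q\le1$.* The function $e^{-r}((rQ)'+rQ)$ decreases to $0$, so $\xi\le1+r$. Thus $-\zeta\ge r^2(1-Q^2)/(1+r)$, and
$$\mathcal W\ge\frac{r^2}{(1+r)^2}\big(2-Q^2(r-1)^2+2r^2Q^4\big)\ge0,$$
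because $Q^2(r-1)^2\le\max(Q^2,Z)\le2$.

*The region $Q>1$.* Here $\zeta>0$ and $\mathcal W=2\zeta(\zeta+\frac32\xi-2)+r^2$. For $r\ge\frac12$, the bound $\xi>1-\zeta/2$ gives
$$\mathcal W\ge\tfrac12\zeta^2-\zeta+r^2\ge-\tfrac14 .$$
For $r<\frac12$, the quantity $\zeta+\frac32\xi$ starts at $3$. Wherever it equals $2$, we have
$$r\big(\zeta+\tfrac32\xi\big)'=\tfrac12+\tfrac32(1-\xi)^2-2r^2>0 .$$
So it stays above $2$, and $\mathcal W>0$. ∎
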